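# Linear arboricity with a polylogarithmic error term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree $\Delta$ decomposes into $\Delta/2+O(\log^3\Delta)$ linear forests. The best previous error term depending only on $\Delta$ was $O(\sqrt\Delta\log^4\Delta)$, due to Lang and Postle. Our result also holds for digraphs. The proof is a nibble in which degree fluctuations are repaired by a flow after every round. For the list version of the problem, we improve the error term of Lang and Postle to $O(\sqrt\Delta\log^{3/2}\Delta)$.

## 1. Introduction

A *linear forest* is a vertex-disjoint union of paths. The *linear arboricity* $\operatorname{la}(G)$ is the least number of linear forests that partition $E(G)$. Akiyama, Exoo and Harary [1] conjectured that $\operatorname{la}(G)\le\lceil(\Delta+1)/2\rceil$ for every graph of maximum degree $\Delta$. Clearly $\operatorname{la}(G)\ge\Delta/2$. The known general upper bounds on $\operatorname{la}(G)-\Delta/2$ are as follows, where $n=|V(G)|$.

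| Authors | Error term |
|---|---|
| Alon [2] | $O(\Delta\log\log\Delta/\log\Delta)$ |
| Alon and Spencer [3] | $O(\Delta^{2/3}\log^{1/3}\Delta)$ |
| Ferber, Fox and Jain [9] | $O(\Delta^{2/3-\alpha})$ for some $\alpha>0$ |
| Lang and Postle [13] | $O(\sqrt\Delta\log^4\Delta)$ |
| Christoph, Draganić, Girão, Hurley, Michel and Müyesser [7] | $O(\log n)$ |

The last two bounds are the best known; see the recent accounts in [4, 8]. In particular, no error term below $\sqrt\Delta$ was known without a restriction on $n$. This square-root barrier is discussed in [7]. We remove it.

**Theorem 1.** *Every graph $G$ of maximum degree $\Delta\ge2$ satisfies*
$$\operatorname{la}(G)\le \frac\Delta2+O(\log^3\Delta).$$

This is an exponential improvement on the error term of Lang and Postle. It improves on [7] when $\log n\gg\log^3\Delta$, while the bound of [7] remains better when $\log n\ll\log^3\Delta$.

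By Euler's theorem, $G$ has an orientation in which all in- and out-degrees are at most $\lceil\Delta/2\rceil$. So Theorem 1 follows from the next result. A *directed linear forest* is a vertex-disjoint union of directed paths.

**Theorem 2.** *Every digraph with all in- and out-degrees at most $d$, where $d\ge2$, decomposes into $d+O(\log^3d)$ directed linear forests.*

Lang and Postle proved their bound in the list setting, sharpening an asymptotic result of Kim and Postle [12]. We improve this bound too, but only by a logarithmic factor.

**Theorem 3.** *There is an absolute constant $C$ with the following property. If $G$ has maximum degree $\Delta\ge2$ and each edge has a list of at least $\Delta/2+C\sqrt\Delta\log^{3/2}\Delta$ colours, then the edges can be coloured from their lists so that each colour class is a linear forest.*

### Method

The main task is to find one spanning linear forest with only $O(\log^2d)$ path ends in each neighbourhood. We build it by merging paths at random over $O(\log d)$ rounds, guided by an almost perfect fractional matching between their ends.

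When the available degrees are about $k$, a round perturbs the vertex sums of this fractional matching by about $k^{-1/2}$. Paying for these errors vertex by vertex leads to the square-root barrier. Instead, we cancel them against each other with a flow, leaving errors of roughly $(\log d)/k$.

The flow exists if a cut condition holds for every set $U$. The signed error of $U$ is controlled by its boundary, because contributions from internal edges cancel. Moreover, $U$ can be approximated well enough using only $O(|U|/k)$ points. This allows the Local Lemma to handle all cuts at once, with no dependence on $n$.

Several ingredients have precedents.

- The passage to digraphs is from Alon [2].
- The nibble with equalising coin flips follows [11, 13, 14].
- Forests with well-distributed ends are used in [7, 15].
- Our approximation of sets is in the spirit of graph containers [17], and is proved by an energy decrement as in Frieze and Kannan [10].
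- The Local Lemma is applied to connected sets of all sizes, as in Bilu and Linial [5].

## 2. Preliminaries

Graphs are finite and simple. Digraphs are finite and have no loops or parallel arcs, but opposite arcs are allowed. All implicit constants are absolute. Unless stated otherwise, $d$ is sufficiently large. We put
$$\ell=\log d,\qquad p=1/24,\qquad q=1-p.$$

Give each vertex $w$ of a digraph an *out-port* $w^+$ and an *in-port* $w^-$. Regarding an arc $ab$ as an edge $a^+b^-$ gives a simple bipartite graph, the *port graph*. Set $\sigma(v)=1$ for out-ports $v$ and $\sigma(v)=-1$ for in-ports.

From now on, *forest* means spanning directed linear forest, and single vertices count as paths. A port is *free* in a forest if no arc of the forest uses it. Each path has one free out-port and one free in-port. We use the following observation.

> $(*)$ Add to a forest some arcs between free ports, such that each arc joins two different paths and no two of the arcs touch the same path. Then the result is a forest.

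### Standard tools

**Flows.** Suppose that an undirected graph has nonnegative edge capacities and real vertex supplies $h(v)$ summing to zero. Suppose also that, for each vertex set $U$, the quantity $|\sum_{v\in U}h(v)|$ is at most the total capacity of the edges leaving $U$. Then some flow within the capacities has net outflow $h(v)$ at every $v$. This is a form of the max-flow min-cut theorem.

**The exponential Efron–Stein inequality** [6, Theorem 2]. Let $Z$ be a function of finitely many independent variables, and let $Z^{(i)}$ be its value after resampling the $i$th variable. Put $Q=\sum_i\mathbb E'(Z-Z^{(i)})^2$, where $\mathbb E'$ averages over the resampling only. If $\lambda,\theta>0$ and $\lambda\theta<1$, then
$$\log\mathbb E\,\mathrm e^{\lambda(Z-\mathbb EZ)}\le\frac{\lambda\theta}{1-\lambda\theta}\log\mathbb E\,\mathrm e^{\lambda Q/\theta}.\tag{1}$$
(The statement in [6] is slightly stronger, as it uses only the positive parts of $Z-Z^{(i)}$.)

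We use the Lovász Local Lemma in the following form.

**Lemma 4.** *Let $\Lambda\ge4$. Consider finitely many bad events determined by independent variables, each event having a positive integer size. Suppose that every event of size $s$ uses at most $s\Lambda$ variables and has probability at most $\Lambda^{-4s}$. Suppose also that each variable is used by at most $\Lambda^s$ events of size $s$. Then with positive probability no bad event occurs.*

*Proof.* Give an event $E$ of size $s$ the weight $a_E=\Lambda^{-3s}$. The events using a given variable have total weight at most $\sum_{s\ge1}\Lambda^{-2s}\le2\Lambda^{-2}$. Hence the product of $1-a_{E'}$ over the events $E'$ sharing a variable with $E$ is at least $\exp(-4s/\Lambda)\ge\Lambda^{-s}$. So $\mathbb P(E)\le a_E\prod(1-a_{E'})$, which is the hypothesis of the general Local Lemma [3]. ∎

### A random selection

Consider finite sets of *items* and *nodes*. Each item $i$ has a weight $x_i\in[0,1]$ and is incident with one, two or three nodes. Assume that the items at each node have total weight at most $2$. Two distinct items *conflict* if they share a node. Write $x(A)=\sum_{i\in A}x_i$.

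**Lemma 5.** *There is a random conflict-free set $M$ of items, determined by independent variables $\omega_i$, such that the event $i\in M$ depends only on the variables of $i$ and of the items conflicting with $i$. It has the following properties.*

**(a)** *$\mathbb P(i\in M)=px_i$.*

**(b)** *Suppose that, for any two distinct nodes, the items incident with both have total weight at most $\kappa$. If $A$ and $A'$ are sets of items incident with distinct nodes $a$ and $a'$ respectively, then*
$$\mathbb P(M\cap A=M\cap A'=\varnothing)=(1-px(A))(1-px(A'))+O(\kappa).$$

**(c)** *Let $f$ be a real function on conflict-free sets with $|f(J)-f(J\setminus\{i\})|\le g_i\le\gamma$ whenever $i\in J$. Suppose that $\sum_i x_ig_i^2\le\nu$. Then, for $\tau>0$ and $0<\lambda\le1/(4\gamma)$,*
$$\mathbb P\big(f(M)>\mathbb Ef(M)+32\lambda\nu+\tau/\lambda\big)\le \mathrm e^{-\tau}.$$
*In particular, $|f(M)-\mathbb Ef(M)|=O(\sqrt{\nu\tau}+\gamma\tau)$ with probability at least $1-2\mathrm e^{-\tau}$.*

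*Proof.* Write $i\sim j$ for conflict, and put $\pi_i=\prod_{j\sim i}(1-x_j/12)$. Then $\pi_i\ge1-6/12=1/2$. Independently for each item $i$, *activate* it with probability $x_i/12$, and if it is active, *mark* it with probability $1/(2\pi_i)$. Let $\omega_i$ record the outcome. Let $M$ consist of the marked items that conflict with no active item. This gives (a).

For (b), note that $M$ contains at most one item from each of $A$ and $A'$. By inclusion–exclusion, it suffices to show that
$$\sum_{i\in A,\,j\in A'}\mathbb P(i,j\in M)=p^2x(A)x(A')+O(\kappa).$$
If $i$ and $j$ share no node, the items conflicting with both have total weight at most $\min(6,9\kappa)$. Hence
$$\mathbb P(i,j\in M)=p^2x_ix_j\prod_{l\sim i,\ l\sim j}(1-x_l/12)^{-1}=p^2x_ix_j(1+O(\kappa)).$$
Pairs sharing a node contribute to the left side only when $i=j$, and so contribute at most $\kappa$. They also satisfy $\sum x_ix_j=O(\kappa)$. Indeed, the items $i\in A$ incident with $a'$ have total weight at most $\kappa$. For every other $i\in A$, the items of $A'$ sharing a node with $i$ have total weight at most $3\kappa$. This proves (b).

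For (c), rescale so that $\gamma=1$. Let $M^{(i)}$ be the selection after resampling $\omega_i$. It differs from $M$ in at most four items, namely $i$ and at most one other item at each node of $i$. Thus
$$(f(M)-f(M^{(i)}))^2\le4\sum_{j\in M\triangle M^{(i)}}g_j^2.$$
Fix the original outcome and an item $j$. We bound $\sum_i\mathbb P'(j\in M\triangle M^{(i)})$, where $\mathbb P'$ refers to the resampling.

- If $j$ is inactive, only $i=j$ contributes, and the sum is at most $x_j/12$.
- If $j\in M$, the sum is at most $1+\sum_{i\sim j}x_i/12\le2$.
- If $j$ is active and $j\notin M$, an item $i\ne j$ contributes only if it is the unique active item conflicting with $j$. The sum is again at most $2$.

So $Q\le8\sum_jg_j^2(\xi_j+x_j)$, where $\xi_j$ indicates that $j$ is active. By independence,
$$\log\mathbb E\,\mathrm e^{Q/8}\le\sum_j\Big(x_jg_j^2+\frac{x_j}{12}(\mathrm e^{g_j^2}-1)\Big)\le2\nu.$$
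Apply (1) with $\theta=8\lambda$, so that $\lambda\theta\le1/2$. We get $\log\mathbb E\,\mathrm e^{\lambda(f-\mathbb Ef)}\le32\lambda^2\nu$, and Markov's inequality gives the tail bound. For the last assertion, apply this bound to $\pm f$ and optimise $\lambda$. ∎

## 3. A forest with few ends in every test set

**Proposition 6.** *There is an absolute constant $C_0\ge1$ such that the following holds for large $d$ and $0\le r\le d/1000$. Let $D$ be a digraph with all in- and out-degrees in $[d-r,d]$. Let $\mathcal T$ be a family of sets of ports, each of size at most $2d$, such that each port lies in at most $2d$ of the sets. Then $D$ has a forest with at most $C_0(r+\log^2d)$ free ports in each $T\in\mathcal T$.*

Fix $D$ and $\mathcal T$ throughout this section.

A *state* is a pair $(F,V)$, where $F$ is a forest and $V$ is a set of ports that are free in $F$. We call the ports in $V$ *live*. Let $B(F,V)$ be the graph on $V$ consisting of those edges of the port graph whose ends lie on different paths of $F$.

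A state $(F',V')$ is a *successor* of $(F,V)$ if $F'\supseteq F$ and $V'\subseteq V$. A port is *lost* in this step if it lies in $V\setminus V'$ and is still free in $F'$.

A *weighting* is a nonnegative function $y$ on the edges of a graph. Write $y(v,U)$ for the total weight of the edges from $v$ to $U$, and $y(v)$ for the total weight at $v$.

### One round

In the next lemma, one weighting $x$ drives the random choices, and several weightings $y$ are repaired simultaneously.

**Lemma 7.** *Let $(F,V)$ be a state, let $B=B(F,V)$, and let $\ell^2\le k\le d$. Let $x$ be a weighting of $B$ with $x(e)\le2/k$ for all edges and $1-\zeta\le x(v)\le1$ for all $v\in V$. Suppose we are given at most $d$ triples $(y,\varepsilon,\eta)$, where $y$ is a weighting of $B$ and, for all edges $e$ and all $v\in V$,*
$$\frac1{2k}\le y(e)\le\frac2k,\qquad |y(v)-1|\le\varepsilon,\qquad 0\le\zeta\le\varepsilon\le\frac1{100},\qquad \frac{\ell}{200\sqrt k}\le\eta\le\frac12.$$
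*Then there is a successor $(F',V')$ with the following properties.*

**(i)** *For each triple there is a weighting $y'$ of $B(F',V')$ such that, for all its edges $e$ and all $v\in V'$,*
$$(1-\eta)\frac{y(e)}q\le y'(e)\le(1+\eta)\frac{y(e)}q,\qquad |y'(v)-y(v)|\le\eta\varepsilon+O\Big(\frac{\ell}{\eta k}\Big).$$

**(ii)** *Each $T\in\mathcal T$ with $|T\cap V|\le3k$ satisfies $|T\cap V'|\le q|T\cap V|+O(\sqrt{k\ell})$ and contains $O(\zeta k+\ell)$ lost ports.*

*Proof.* **Step 1: the experiment.** Take the paths of $F$ as nodes. There are two kinds of item.

- Each edge $uv$ of $B$ is an item of weight $x(uv)$. It uses the ports $u,v$ and is incident with their two paths.
- Each $v\in V$ has a *stop item* of weight $1-x(v)$. It uses only $v$ and is incident with the path of $v$.

The items using a given port have total weight $1$. So Lemma 5 applies, with $\kappa=4/k$. Let $M$ be the selection. Obtain $F'$ by adding the selected arcs to $F$, and let $V'$ be the set of ports of $V$ used by no selected item.

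By $(*)$, the pair $(F',V')$ is a successor. The lost ports are those whose stop items were selected. By Lemma 5(a) and (b), for $v\in V$ and $uv\in E(B)$,
$$\mathbb P(v\in V')=q,\qquad \mathbb P(u,v\in V')=q^2+O(1/k).\tag{2}$$

For a given triple $(y,\varepsilon,\eta)$, put $\alpha=\eta/100$. Define $\hat y(uv)=y(uv)/q$ if $u,v\in V'$, and $\hat y(uv)=0$ otherwise. Define the *signed error*
$$h(v)=\begin{cases}\sigma(v)\big(y(v)-\hat y(v)\big)&\text{if }v\in V',\\0&\text{if }v\in V\setminus V'.\end{cases}$$
For $W\subseteq V$, put $h(W)=\sum_{v\in W}h(v)$. An edge *crosses* $W$ if it has exactly one end in $W$. Let $\partial W$ and $\hat\partial W$ be the total weights of the crossing edges under $y$ and $\hat y$ respectively.

**Step 2: a fixed cut.** We claim that, for fixed $W\subseteq V$ and $\tau>0$, with probability at least $1-2\mathrm e^{-\tau}$,
$$|h(W)|\le\alpha\,\hat\partial W+\alpha\varepsilon|W|+O\big(|W|/k+\tau/\alpha\big).\tag{3}$$

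By (2), $\mathbb E\hat y(uv)=(q+O(1/k))y(uv)$. Hence $\mathbb Eh(v)=O(1/k)$ and $\mathbb E\hat\partial W\ge\partial W/2$. So each of the two functions $f=\pm h(W)-\alpha\hat\partial W$ satisfies
$$\mathbb Ef\le-\frac\alpha2\,\partial W+O(|W|/k).\tag{4}$$

The two ends of an edge have opposite signs, so the edges inside $W$ cancel in $h(W)$. Thus
$$h(W)=\sum_{v\in W\cap V'}\sigma(v)y(v)-\sum_{v\in W,\ u\notin W}\sigma(v)\hat y(uv).\tag{5}$$
Consider adding or removing one item $i$. The first sum in (5) changes by at most $c_i$, where

- $c_i=2\varepsilon$ if $i$ is an edge inside $W$;
- $c_i=2$ if $i$ is a crossing edge or the stop item of a port in $W$;
- $c_i=0$ otherwise.

Since $x\le4y$ on edges and each stop item has weight at most $\varepsilon$, we have $\sum_i x_ic_i^2=O(\partial W+\varepsilon|W|)$.

For $v\in V$, let $b(v)\le2$ be the $y$-weight of the crossing edges at $v$. Let $b_i$ be the sum of $b(v)$ over the ports used by $i$. Both $\hat\partial W$ and the second sum in (5) change by at most $b_i/q$. Moreover,
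$$\sum_i x_ib_i^2\le2\sum_v b(v)^2\le8\,\partial W.$$

So Lemma 5(c) applies to $f$ with $\gamma=O(1)$ and $\nu=O(\partial W+\varepsilon|W|)$. Take $\lambda$ to be a sufficiently small absolute constant times $\alpha$, so that $\lambda\le 1/(4\gamma)$ and $32\lambda\nu\le\frac\alpha2(\partial W+\varepsilon|W|)$. Together with (4), this proves (3).

**Step 3: a small family of cuts.** Let $Y$ be the symmetric $V\times V$ matrix with entries $y(uv)$ on edges of $B$ and zeros elsewhere. Its row and column sums are at most $2$. Put $\beta=k/40$. For an integer vector $z\in\mathbb Z^V$, define
$$W(z)=\{v\in V:\ \beta\,(Y^2z)(v)\ge1/2\}.$$
We consider only the finitely many $z$ with $\|z\|_1\le400|V|$. Since $\|Y^2z\|_1\le4\|z\|_1$,
$$|W(z)|\le k\|z\|_1/5.\tag{6}$$
Let $B^*$ be the graph on $V$ joining ports at distance at most $5$ in $B$. Call $z\ne0$ *connected* if its support induces a connected subgraph of $B^*$.

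We now choose $M$ so that all the following statements hold, for a suitable absolute constant $C_1$.

- **(A)** Conclusion (ii) holds.
- **(B)** For each triple and each $v\in V$, we have $|y(v,V')-qy(v)|=O(\sqrt{\ell/k})$.
- **(C)** For each triple and each connected $z$,
$$|h(W(z))|\le\alpha\,\hat\partial W(z)+\alpha\varepsilon|W(z)|+C_1\ell\|z\|_1/\alpha.\tag{7}$$

We apply Lemma 4. Each failure of an instance of (A) or (B) is a bad event of size $1$. A failure of (7) is a bad event of size $\|z\|_1$.

First we check the dependencies. The event $v\in V'$ uses $O(d^2)$ variables, and each variable is used by $O(d^2)$ such events. Inequality (7) depends only on the survival of the ports within $B$-distance $3$ of the support of $z$.

There are $d^{O(s)}$ connected vectors with $\|z\|_1=s$ whose support contains a given port. Indeed, the support is traced by a walk of length at most $2s$ in $B^*$, which has maximum degree $d^{O(1)}$, and each support carries at most $4^s$ such vectors. Together with the assumptions on $\mathcal T$ and on the number of triples, this shows that the counting hypotheses of Lemma 4 hold with some $\Lambda=d^{O(1)}$.

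For an event of size $s$, take $\tau=5s\log\Lambda=O(s\ell)$, so that $2\mathrm e^{-\tau}\le\Lambda^{-4s}$. The required probability bound for (C) follows from (3) and (6). For (A) and (B), apply Lemma 5(c) with the following parameters.

| Function | Mean | $\gamma$ | $\nu$ |
|---|---|---|---|
| $\lvert T\cap V'\rvert$ | $q\lvert T\cap V\rvert$ | $2$ | $6k$ |
| number of lost ports in $T$ | at most $3\zeta k$ | $1$ | $3\zeta k$ |
| $y(v,V')$ | $qy(v)$ | $4/k$ | $8/k$ |

So Lemma 4 applies. Fix an outcome satisfying (A), (B) and (C).

Inequality (7) now holds for disconnected $z$ as well. To see this, split $z=\sum_j z_j$ according to the components of its support in $B^*$. The supports of the vectors $Y^2z_j$ are at mutual distance at least $2$ in $B$. So $W(z)$ is the disjoint union of the sets $W(z_j)$, and no edge joins two of these sets. Thus $h(W(z))$ and every term on the right of (7) are additive over the components. The case $z=0$ is trivial.

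**Step 4: all cuts.** Fix a triple. We claim that there is $\delta=\eta\varepsilon+O(\ell/(\eta k))$ such that
$$|h(U)|\le\eta\,\hat\partial U+\delta|U|\qquad\text{for every }U\subseteq V'.\tag{8}$$

Fix $U$. We first find an integer vector $z$ with
$$\|z\|_1\le400|U|/k,\qquad \|Y\mathbf 1_U-\beta Y^2z\|_\infty\le1/10.\tag{9}$$
Start with $z=0$, and write $w=\mathbf 1_U-\beta Yz$. As long as some $v$ has $|(Yw)(v)|>1/10$, add the sign of $(Yw)(v)$ to $z(v)$. Since $\|Y\mathbf 1_v\|_2^2\le4/k$, such an update decreases $\|w\|_2^2$ by
$$2\beta|(Yw)(v)|-\beta^2\|Y\mathbf 1_v\|_2^2\ \ge\ \frac k{200}-\frac k{400}=\frac k{400}.$$
Initially $\|w\|_2^2=|U|$. So the process stops after at most $400|U|/k$ updates, which proves (9).

Put $W=W(z)$ and $S=U\triangle(W\cap V')$. By (6), $|W|\le80|U|$. By (B), every $v\in V'$ satisfies
$$y(v,V')\ge0.9,\qquad \hat y(v)\le2,\qquad |h(v)|=O(\sqrt{\ell/k})\le\alpha.$$
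The last inequality uses the lower bound on $\eta$ and the fact that $d$ is large.

Let $v\in S$. If $v\in W\setminus U$, then (9) gives $y(v,U)\ge0.4$. If $v\in U\setminus W$, then (9) gives $y(v,U)\le0.6$, and so $y(v,V'\setminus U)\ge0.3$. In both cases the edges at $v$ that cross $U$ have $\hat y$-weight at least $0.3$. Hence $0.3|S|\le2\hat\partial U$, and therefore
$$|S|\le7\,\hat\partial U,\qquad \hat\partial W\le\hat\partial U+2|S|\le15\,\hat\partial U.$$
Using (7) and (9), we obtain
$$|h(U)|\le|h(W)|+\alpha|S|\le22\alpha\,\hat\partial U+80\alpha\varepsilon|U|+\frac{400C_1\ell}{\alpha k}|U|.$$
As $\alpha=\eta/100$, this proves (8).

**Step 5: the repair.** Give each edge $e$ of $B[V']$ capacity $\eta\hat y(e)$. Add a root, joined to every $v\in V'$ by an edge of capacity $\delta$. Give each $v\in V'$ supply $h(v)$, and give the root supply $-h(V')$. By (8), a feasible flow exists.

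Let $\varphi(e)$ be the signed flow along an edge $e$ of $B[V']$, measured from its out-port to its in-port. Then $|\varphi(e)|\le\eta\hat y(e)$ and
$$\Big|\sigma(v)\sum_{e\ni v}\varphi(e)-h(v)\Big|\le\delta\qquad(v\in V'),$$
where the sum is over edges of $B[V']$. Thus $y'=\hat y+\varphi$ satisfies the edge bounds in (i), and $|y'(v)-y(v)|\le\delta$.

Finally, $B(F',V')$ is obtained from $B[V']$ by deleting the edges that join the two free ports of a path of $F'$. This removes at most one edge at each port, of weight $O(1/k)$. So the restriction of $y'$ to $B(F',V')$ satisfies (i). ∎

### Proof of Proposition 6

Put $k_t=q^td$, and let $m$ be the largest integer with $k_m\ge\ell^2$. Then $m=O(\ell)$ and $k_m=O(\ell^2)$.

We maintain a separate weighting for each future round $j$. In round $t<j$, it is repaired with the parameter
$$\eta_{t,j}=\frac{q^{(j-t)/2}}{200}=\frac1{200}\sqrt{\frac{k_j}{k_t}}\ \ge\ \frac{\ell}{200\sqrt{k_t}}\qquad(0\le t<j\le m).$$
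Let $C_2$ bound the implicit constants in Lemma 7. Since $1-\sqrt q\ge1/48$, summing geometric series gives
$$\sum_{t<j}\eta_{t,j}\le\frac14,\qquad \sum_{t<j}\frac{C_2\ell}{\eta_{t,j}k_t}=\frac{200C_2\ell}{k_j}\sum_{t<j}q^{(j-t)/2}\le\frac{C_3\ell}{k_j}\tag{10}$$
for an absolute constant $C_3$. Define
$$\varepsilon_j=\frac{2r}d+\frac{2C_3\ell}{k_j}.$$
These numbers increase with $j$, and $2\varepsilon_m\le1/100$ for large $d$.

We construct successive states $(F_t,V_t)$ for $0\le t\le m$, together with weightings $y_{t,j}$ of $B(F_t,V_t)$ for $t\le j\le m$, such that
$$\prod_{s<t}(1-\eta_{s,j})\le k_t\,y_{t,j}(e)\le\prod_{s<t}(1+\eta_{s,j}),\tag{11}$$
$$|y_{t,j}(v)-1|\le\frac rd+\sum_{s<t}\Big(2\eta_{s,j}\varepsilon_j+\frac{C_2\ell}{\eta_{s,j}k_s}\Big),\tag{12}$$
$$\frac{|T\cap V_t|}{k_t}\le2+\frac{C_2}q\sum_{s<t}\sqrt{\ell/k_s}\qquad(T\in\mathcal T).\tag{13}$$
Initially $F_0$ has no arcs, all ports are live, and $y_{0,j}\equiv1/d$.

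Suppose that (11)–(13) hold at time $t$. By (10), and since $\sum_{s<m}\sqrt{\ell/k_s}=O(\ell^{-1/2})$, they imply
$$\frac1{2k_t}\le y_{t,j}(e)\le\frac2{k_t},\qquad |y_{t,j}(v)-1|\le\varepsilon_j,\qquad |T\cap V_t|\le3k_t.$$
If $t<m$, we may therefore apply Lemma 7 with
$$k=k_t,\qquad x=\frac{y_{t,t}}{1+\varepsilon_t},\qquad \zeta=2\varepsilon_t,$$
and with the triples $(y_{t,j},2\varepsilon_j,\eta_{t,j})$ for $t<j\le m$. Its conclusions give (11)–(13) at time $t+1$.

Every port that is free in $F_m$ is either still live or was lost in some round. So the number of free ports in any $T\in\mathcal T$ is at most
$$3k_m+\sum_{t<m}O(\varepsilon_tk_t+\ell)=O(\ell^2)+\sum_{t<m}O(rq^t+\ell)=O(r+\ell^2).\qquad∎$$

## 4. Proof of Theorems 1 and 2

We use Proposition 6 to find many arc-disjoint forests whose ends lie in pairwise disjoint vertex sets.

**Lemma 8.** *There is an absolute constant $c>0$ such that the following holds for large $d$, with $t=\lfloor cd/\log^2d\rfloor$. Every digraph $D$ with all in- and out-degrees at most $d$ has $t$ arc-disjoint forests whose removal leaves all in- and out-degrees at most $d-t+1$.*

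*Proof.* We may assume that all in- and out-degrees equal $d$. To see this, take a disjoint copy of $D$ with all arcs reversed, and write $w'$ for the copy of $w$. Add the arc $ww'$ if $d^+(w)<d$, and add $w'w$ if $d^-(w)<d$. This raises every deficient degree by one. Repeating the construction embeds $D$ in a $d$-regular digraph, and the conclusion for that digraph restricts to $D$.

Put
$$\mu=\frac1{16C_0},\qquad K=\frac{\ell^2}\mu,\qquad t=\Big\lfloor\frac{\mu d}{4K}\Big\rfloor,$$
so that $c=\mu^2/4$. Below, *neighbourhood* means in- or out-neighbourhood.

We construct arc-disjoint forests $F_1,\dots,F_t$ and disjoint vertex sets $R_1,\dots,R_t$. Write $D_i$ for $D$ with the arcs of $F_1,\dots,F_i$ removed, and put $U_i=R_1\cup\dots\cup R_i$. We maintain two properties.

1. Every vertex outside $R_j$ has in-degree and out-degree $1$ in $F_j$.
2. Every neighbourhood in $D_i$ contains at most $3Ki$ vertices of $U_i$.

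Since the sets $R_j$ are disjoint, property 1 implies that all in- and out-degrees of $D_i$ lie in $\{d-i,d-i+1\}$. For $i=t$ this proves the lemma.

Suppose that $i<t$ forests have been constructed. Each neighbourhood in $D_i$ has at most $d$ vertices, of which at least $d-i-3Ki\ge(1-\mu)d$ lie outside $U_i$. Independently, declare each vertex outside $U_i$ a *source* with probability $K/d$, a *sink* with probability $K/d$, and neither otherwise.

By Chernoff's inequality, the number of sources in a given neighbourhood lies in
$$[(1-2\mu)K,\ (1+\mu)K]\tag{14}$$
with probability $1-\exp(-\Omega(\ell^2))$. The same holds for sinks. By Lemma 4 with $\Lambda=4d$, we can make all these counts lie in (14) simultaneously. Let $R_{i+1}$ be the set of sources and sinks. Neighbourhoods only shrink when arcs are removed, so property 2 is preserved.

Let $H=D_i-R_{i+1}$. By (14), any two of its in- and out-degrees differ by at most $r=1+6\mu K=1+6\ell^2$. The largest of these degrees, $d'$, lies in $[d/2,d]$.

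For each port of a vertex in $R_{i+1}$, form a test set consisting of the ports of $H$ adjacent to it in the port graph of $D_i$. These sets have size at most $d\le2d'$, and each port lies in at most $2d'$ of them. Proposition 6, applied with $d'$, gives a forest $F$ of $H$ with at most
$$C_0(r+\ell^2)\le8C_0\ell^2=K/2$$
free ports in each test set.

Consider the arcs of $D_i$ from the last vertices of the paths of $F$ to the sinks. Each last vertex sends at least $(1-2\mu)K\ge K/2$ such arcs, and each sink receives at most $K/2$. By Hall's theorem, every path of $F$ can be extended forwards to its own sink. In the same way, every path can be extended backwards to its own source.

Sources and sinks are disjoint and lie outside $H$. So the extended paths, together with the unused vertices of $R_{i+1}$, form a forest $F_{i+1}$ of $D_i$. It satisfies property 1. ∎

*Proof of Theorem 2.* Apply Lemma 8 repeatedly until the degree bound is at most a sufficiently large absolute constant. The remaining arcs split greedily into $O(1)$ matchings.

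Each application uses $t$ forests and lowers the degree bound by $t-1$. So the total number of forests is at most $d+O(1)$ plus the number of applications. Each application multiplies the degree bound by at most $1-c/(2\log^2d)$, where $d$ is the initial bound. Hence there are $O(\log^3d)$ applications. ∎

As noted in the introduction, Theorem 1 follows.

## 5. The list version

This section is independent of Sections 3 and 4. As in Reed and Sudakov [16], we run a nibble until the lists are much larger than the colour degrees, so no colours need to be reserved. Observation $(*)$ prevents cycles.

Orient $G$ so that all in- and out-degrees are at most $d=\lceil\Delta/2\rceil$. We may assume that $d$ is large, since bounded degrees are handled by greedy proper edge-colouring after increasing $C$.

A *slot* is a pair $(v,c)$ consisting of a port and a colour. An *$(L,N)$-colouring* is a partial colouring of the arcs from their lists, together with a sublist $\mathcal L(e)$ of size exactly $L$ for each uncoloured arc $e$, such that:

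- each colour class $F_c$ is a forest;
- $F_c+e$ is a forest whenever $e$ is uncoloured and $c\in\mathcal L(e)$;
- for each slot $(v,c)$, the number $n(v,c)$ of uncoloured arcs $e$ at $v$ with $c\in\mathcal L(e)$ is at most $N$.

**Lemma 9.** *There is an absolute constant $C_4$ with the following property. Let $\ell^2\le L\le2d$ and $L/100\le N\le L$, and put $a=1-pN/L$. If an $(L,N)$-colouring exists, then so does an $(L',N')$-colouring, where*
$$L'=\big\lfloor a^2L-C_4\sqrt{L\ell}\big\rfloor,\qquad N'=qaN+C_4\sqrt{L\ell}.$$

*Proof.* Take as nodes the uncoloured arcs and the pairs $(P,c)$, where $P$ is a path of $F_c$. There are two kinds of item.

- For each uncoloured $e$ and each $c\in\mathcal L(e)$, there is an item $(e,c)$ of weight $1/L$. It is incident with $e$ and with the two paths of $F_c$ that $e$ joins. It uses the two slots of colour $c$ at the ports of $e$.
- For each slot $(v,c)$ with $v$ free in $F_c$, there is a stop item of weight $(N-n(v,c))/L$. It uses this slot and is incident with its path in $F_c$.

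Lemma 5 applies with $\kappa=2/L$. Give $e$ colour $c$ whenever $(e,c)\in M$. By $(*)$, the colour classes remain forests. Each uncoloured arc stays uncoloured with probability $q$. Say that a slot $(v,c)$ with $v$ free in $F_c$ *survives* if no selected item uses it. This has probability $a$.

Consider the following counts. Their means are given by Lemma 5(a) and (b).

- $X_e$ counts the colours $c\in\mathcal L(e)$ for which both slots of $(e,c)$ survive. Its mean is $a^2L+O(1)$.
- $Z_e$ counts the colours $c\in\mathcal L(e)$ for which a selected item $(e',c)$ joins the same two paths of $F_c$ as $e$, in the opposite direction. There is at most one candidate $e'$ for each $c$, so $\mathbb EZ_e\le1$.
- $X_{v,c}$ counts the arcs $e$ at $v$ with $c\in\mathcal L(e)$ that stay uncoloured and whose other slot of colour $c$ survives. Its mean is at most $qaN+O(1)$.

Each count depends on $O(d^2)$ items of total weight $O(L)$, and one item changes it by at most $2$. Each item affects $O(d)$ counts and conflicts with $O(d)$ items. By Lemma 5(c) with $\tau=O(\ell)$, and Lemma 4, there is an outcome in which every count is within $O(\sqrt{L\ell})$ of its mean.

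For an arc $e$ that is still uncoloured, keep the colours counted by $X_e$ but not by $Z_e$. In each such colour, the ports of $e$ are still free. They also still lie on different paths, because each old path was touched by at most one selected arc. Trimming the lists to size $L'$ gives the required colouring. ∎

*Proof of Theorem 3.* Start with the empty colouring and
$$N_0=d,\qquad L_0=\lceil d+A\sqrt d\,\ell^{3/2}\rceil,$$
where $A\ge1$ is a large absolute constant. The implicit constants below do not depend on $A$.

Put $u_t=L_t/N_t-1$, and apply Lemma 9 as long as $u_t\le99$. Since $aL/(qN)-1=(L/N-1)/q$, each application gives
$$u_{t+1}\ge\frac{u_t}q-O\big(\sqrt{\ell/L_t}\big),\qquad L_t\ge L_{t+1}\ge q^2L_t\Big(1-O\big(\sqrt{\ell/L_t}\big)\Big).\tag{15}$$
We claim that throughout the process
$$L_t\ge q^{2t}d/2,\qquad u_t\ge q^{-t}u_0/2.\tag{16}$$

Suppose that (16) holds up to time $t$, and that $u_t\le99$. Since $u_0\ge A\ell^{3/2}/\sqrt d$, we have $q^{-t}\le198\sqrt d/\ell^{3/2}$. Hence $t=O(\ell)$ and $L_t=\Omega(\ell^3)$, so Lemma 9 applies. Moreover,
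$$\sum_{s\le t}\sqrt{\ell/L_s}=O\big(q^{-t}\sqrt{\ell/d}\big)=O(1/\ell).$$
With (15), this gives the first part of (16) at time $t+1$. For the second part, (15) and (16) give
$$q^{t+1}u_{t+1}\ge u_0-\sum_{s\le t}O\big(q^s\sqrt{\ell/L_s}\big)\ge u_0-O\big(\ell^{3/2}/\sqrt d\big)\ge u_0/2,$$
provided $A$ is large enough. This proves (16). In particular, the process ends with an $(L,N)$-colouring in which $L>100N$.

Now give each uncoloured arc an independent uniformly random colour from its sublist. For each pair of distinct items $(e,c)$ and $(e',c)$ touching a common path of $F_c$, consider the bad event that both are chosen. It has probability $L^{-2}$. Each item lies in at most $4N$ such pairs, so each bad event shares a variable with at most $8NL$ bad events, including itself.

Since $8\mathrm eN/L<1$, the symmetric Local Lemma gives an outcome with no bad event. By $(*)$, every colour class is then a linear forest. Finally, $L_0=\Delta/2+O(\sqrt\Delta\log^{3/2}\Delta)$ once $A$ is fixed. ∎
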